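\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}

\newcommand{\m}{\mathbf m}
\newcommand{\dd}{\mathbf d}
\newcommand{\bmu}{\boldsymbol\mu}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cM}{\mathcal M}
\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\Nb}{\overline N}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\irr}{\mathrm{irr}}

\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\newtheorem*{conjecture*}{Conjecture}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\begin{document}

\title[Lyapunov exponents in fixed genus]{The decay rate of Lyapunov exponents over strata of quadratic differentials of fixed genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We show that the sum of the positive Lyapunov exponents of the Hodge bundle over any stratum $\cQ(m_1,\dots,m_n)$ of quadratic differentials is comparable to $(m_1^2+\dots+m_n^2)^{-1/2}$, with constants depending only on the genus. In particular it is $O(1/\sqrt p)$ for strata with $p$ poles. This proves Fougeron's conjecture, with no assumption on the zeros. We also determine the order of magnitude of all Masur--Veech volumes in fixed genus.
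\end{abstract}

\section{Introduction.}

The deviation in homology of the leaves of a half-translation surface of genus $g$ is governed by Lyapunov exponents $\lambda_1^+\ge\dots\ge\lambda_g^+\ge0$. Their sum $L^+$ is a normalized degree of the Hodge bundle, and Eskin, Kontsevich and Zorich expressed it through a Siegel--Veech constant \cite{EKZ}. After their study \cite{GH} of loci with zero exponents, Grivaux and Hubert predicted that the exponents become small when the number $p$ of simple poles grows. This fails for individual orbit closures: Delecroix and Zorich gave examples of genus one with $p$ arbitrarily large and $\lambda_1^+=2/3$ \cite{DZ}.

Fougeron \cite{F} confirmed the prediction in the presence of a large zero. If a stratum has a zero of order $m\ge2g$, then its Teichm\"uller curves, and hence the stratum itself, satisfy $L^+\le(3g-1)g/(m+2)$. His proof uses filtrations in the spirit of Yu--Zuo \cite{YZ} and Chen--M\"oller \cite{CM}, a method taken further by Chen and Yu \cite{CY}. Such bounds give no decay when the zeros have bounded orders. On the basis of experiments he proposed the following.

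\begin{conjecture*}[Fougeron]
In fixed genus, the connected components of strata with $p$ poles satisfy $\lambda_1^+=O(1/\sqrt p)$.
\end{conjecture*}

Chen, M\"oller and Sauvaget \cite{CMS} proved this for the principal strata, where all zeros are simple. They also showed that the Masur--Veech volumes of these strata grow like $p^{g/2}$, after normalization. At the other extreme, Rafi and Zorich \cite{RZ} recently found a growth like $p^g$ when one zero is large and the others are fixed, and asked how the two regimes are interpolated.

We treat all strata. We list the poles among the singularities, with order $-1$, and put
$$\sigma=\sqrt{m_1^2+\dots+m_n^2},\qquad v(m)=\pi^{m+1/2}\,\frac{\Gamma(m/2+1)}{\Gamma(m/2+3/2)}.$$

\begin{theorem*}
For each $g\ge1$ there are constants $c_g,C_g>0$ such that every connected component $\cQ$ of every stratum $\cQ(m_1,\dots,m_n)$ of genus $g$ satisfies
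$$\frac{c_g}{\sigma}\le L^+(\cQ)\le\frac{C_g}{\sigma}.$$
Moreover, every nonempty stratum of genus $g$ satisfies
$$c_g\,\sigma^g\le\frac{\Vol\cQ(m_1,\dots,m_n)}{v(m_1)\cdots v(m_n)}\le C_g\,\sigma^g.$$
\end{theorem*}

Since $\sigma\ge\sqrt p$, the conjecture follows. Since $\sigma\ge\max m_i$, we also recover Fougeron's rate for strata. As $L^+/g\le\lambda_1^+\le L^+$, the order of $\lambda_1^+$ is determined for every stratum. We do not compute the constants. The examples of \cite{DZ} rule out such a bound for all Teichm\"uller curves, but the exceptions are confined.

\begin{corollary*}
Each component $\cQ$ contains a finite union of proper affine invariant submanifolds such that the orbit closure of any surface outside this union satisfies $L^+\le2C_g/\sigma$. This applies in particular to Teichm\"uller curves.
\end{corollary*}

In Section 3 we bound $L^+$ by the defect in an inequality between volumes. Similar ingredients were used in \cite{AEZ} and \cite{RZ} in the opposite direction, to deduce volumes from exponents. In Section 4 we estimate this defect for a family of Hodge integrals, and in Section 5 we show that these integrals approximate the volumes.

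When all the orders are odd, the volume is a top self-intersection number. This is a theorem of \cite{CMS}, which builds on \cite{Sa} and \cite{CMZ1}. For even zeros \cite{CMS} only gives a conjectural formula. We do not prove that formula, but replace it by one involving a determinant of height pairings (Lemma \ref{wick}). The boundary terms that we then meet are of the ``sunflower'' kind found for odd strata in \cite{DGY} and \cite{MP}.

\section{Background material.}

\subsection*{Strata.}
A signature of genus $g$ is a list $\m=(m_1,\dots,m_n)$ of integers $m_i\ge-1$ with sum $4g-4$. It has $p$ entries equal to $-1$, $r$ even entries and $s$ odd entries. The stratum $\cQ(\m)$ consists of the quadratic differentials which are not squares and have labeled singularities $z_i$ of orders $m_i$. We write $\m_S$ for the sublist indexed by $S$ and $m_S$ for its sum. The list $\m-k_j$ is obtained by subtracting $k$ from the entry $m_j$.

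Volumes are normalized as in \cite{AEZ,Go}. We put
$$V(\m)=(2g-3+n)!\,\Vol\cQ(\m),\qquad N(\m)=\frac{V(\m)}{\prod v(m_i)},\qquad B(\m)=n!\,n^{2g-3}\sigma^g.$$
The second assertion of the theorem reads $N\asymp B$. By \cite[Theorem 1.1]{AEZ},
\begin{equation}\label{genus0}
N(\m)=2\pi^2(n-3)!\quad\text{in genus }0.
\end{equation}
An entry $0$ is a marked regular point, and adding one multiplies $N$ by $2g-2+n$. Such entries occur only in auxiliary signatures, and their number stays bounded in terms of $g$.

The constants in $O$, $\lesssim$ and $\asymp$ depend only on $g$. Only finitely many signatures have a given number of poles, so we may always assume that $p$ is large. The stratum is then connected \cite{La,CM}, and
$$n\asymp p,\qquad\sqrt n\lesssim\sigma\lesssim n.$$

\subsection*{Siegel--Veech constants.}
Let $c_\irr$ be the area Siegel--Veech constant of the nonseparating cylinders. Let $c_S$ be that of the cylinders whose core curve bounds a disk containing exactly the singularities in $S$. By Gauss--Bonnet, $c_S=0$ unless $m_S=-2$. We use Goujard's formula \cite[Theorem 1]{Go} for four kinds of configurations with one cylinder.

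Suppose that the outer boundary of a cylinder of type $S$ is a closed saddle connection at a zero $z_j$. If the inner boundary joins two poles (a pocket), or is a closed saddle connection at a zero $z_i$ (a dumbbell), the contribution to $c_S$ is respectively
$$\frac{m_j}2\,\frac{V(\m_{S^c}-2_j)}{V(\m)},\qquad\frac{m_im_j}4\,\frac{V(\m_S-2_i)\,V(\m_{S^c}-2_j)}{V(\m)}.$$
These are the same expressions as in genus $0$. We have $m\,v(m-2)/v(m)=(m+1)/\pi^2$ and $\sum_{i\in S}(m_i+1)=|S|-2$. With \eqref{genus0} this gives
\begin{equation}\label{sv}
2\pi^2c_S\,N(\m)\ge(|S|-2)!\sum_{j\notin S}(m_j+1)\,N(\m_{S^c}-2_j).
\end{equation}

A nonseparating cylinder may be bounded by closed saddle connections at two zeros $z_i,z_j$. This configuration has combinatorial constant $\asymp m_im_j$. The cylinder may also be a handle attached at one zero $z_i$ of order at least $8$. This gives $\asymp m_i$ configurations, each with constant $\asymp m_i$. Hence, summing over zeros only,
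\begin{equation}\label{svirr}
c_\irr\,N(\m)\gtrsim\sum_{i<j}m_im_j\,N(\m-2_i-2_j)+\sum_{m_i\ge8}m_i^2\,N(\m-4_i).
\end{equation}

\subsection*{Classes on the space of double covers.}
Let $\cM$ be the space of admissible double covers $\hat X\to X$ of stable $n$-pointed curves of genus $g$, branched at the $z_i$ with $m_i$ odd. We choose a preimage $z_j^+$ of each even point, call the other one $z_j^-$, and divide all integrals by $2^r$. The classes $\psi_i$ are pulled back from $\Mb_{g,n}$.

Let $E$ be the anti-invariant part of the Hodge bundle of $\hat X$. It is nef, and has rank $e=g-1+s/2$ when $s>0$. On the bundle $\mathbb P(E)$ of lines put
$$\xi=c_1(\mathcal O(1)),\qquad\zeta=(-1)^e\xi^{2e-1}.$$
Mumford's relation $c(E)c(E^\vee)=1$ and the relation $\sum c_i(E)\xi^{e-i}=0$ show that $\xi^{2e}=0$, that $\zeta$ is a multiple of $c_e(E)$, and that $\zeta$ pushes forward to $c_e(E)$.

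We say that a cover is of \emph{compact type} if the dual graph of $\hat X$ has no nonzero anti-invariant cycle. Its Prym variety is then an abelian variety. On any other boundary stratum a residue gives a trivial quotient of $E$, so $c_e(E)$ and $\zeta$ vanish there.

Over the compact type locus, each divisor $z_j^+-z_j^-$ defines a section $\nu_j$ of the Prym variety. An \emph{Abelian tail} is a subcurve of $X$ attached at one node, over which the cover is trivial. We define divisor classes $h_{ij}=h_{ji}$, indexed by the even points, by
\begin{equation}\label{height}
h(\mathbf a)=\sum_{i,j}a_ia_jh_{ij}=\sum_ja_j^2\psi_j-\sum_\Delta\Big(\sum_{j\in\Delta}\pm a_j\Big)^2\Delta.
\end{equation}
Here $\Delta$ runs over the boundary divisors with an Abelian tail, the inner sum is over the points on the tail, and the signs record the sheets of the $z_j^+$.

Up to a universal factor, $h(\mathbf a)$ is the Deligne self-pairing of $\sum a_j(z_j^+-z_j^-)$, twisted by the tails to multidegree zero (compare \cite{Ha}). On the compact type locus it is therefore the pull-back of the polarization by $\sum a_j\nu_j$. Lift $\nu_j$ locally to the flat symplectic bundle $\mathsf H=H^1(\hat X,\mathbb R)^-$. Then $h_{ij}$ is represented by a universal multiple of the Betti form $\langle d\nu_i,d\nu_j\rangle$, and the forms $h(\mathbf a)$ are semipositive.

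\section{Lyapunov exponents.}

\begin{lemma}\label{reduction}
Any Teichm\"uller curve in $\cQ(\m)$, and the stratum itself, satisfy
$$\frac{\pi^2}3c_\irr\le L^+\le\frac{g^2}n\Big(n-4\pi^2\sum_S(|S|-1)c_S\Big).$$
\end{lemma}

\begin{proof}
Consider a Teichm\"uller curve, mapped to $\Mb_{g,n}$ after a finite base change. Divide all degrees by the opposite of the Euler characteristic of the open base curve. Then
$$L^+=2\lambda,\qquad\psi_i=\frac1{m_i+2},\qquad\delta_{0,S}=2\pi^2c_S,\qquad\delta_\irr=2\pi^2c_\irr;$$
see \cite{EKZ} and \cite[Section 4]{CM}. In the last two identities both sides are sums, over the cusps, of the moduli of the cylinders of the given type. The lower bound follows from $12\lambda\ge\delta_\irr$, which holds because $12\lambda-\delta$ is nef on $\Mb_g$, and zero on $\Mb_{1,1}$.

Let $\psi_i'=\psi_i-\sum_{S\ni i}\delta_{0,S}\ge0$ be the cotangent class pulled back from $\Mb_{g,1}$. Filter the Hodge bundle of the one-pointed stable family by the order of vanishing at $z_i$. The nonzero graded pieces inject into the powers $w_1<\dots<w_g$ of the cotangent line, where the $w_k\le2k-1$ are the Weierstrass gaps of the generic fiber. Hence $\lambda\le g^2\psi_i'$. Multiply by $m_i+2$ and sum over $i$. Since $\sum(m_i+2)\ge2n$, and $\sum_{i\in S}(m_i+2)=2|S|-2$ when $m_S=-2$, we obtain the upper bound.

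Square-tiled surfaces are dense, and there are countably many affine invariant manifolds \cite{EMM}. So there is a sequence of Teichm\"uller curves of which each proper affine invariant submanifold contains only finitely many. By \cite[Theorem 2.3]{EMM} their measures converge to the Masur--Veech measure. Now $L^+$ is the integral of a bounded continuous function \cite{EKZ}, so it converges. By the Siegel--Veech formula, $c_S$ and $c_\irr$ are integrals of non-negative lower semicontinuous functions, so they can only drop in the limit. Both inequalities therefore persist.
\end{proof}

\begin{remark}
The inequality $\lambda\le g^2\psi_i'$ is the filtration argument of \cite{YZ,F,CY}. On its own it gives $L^+\le2g^2/(m_i+2)$ for every Teichm\"uller curve and every $i$.
\end{remark}

From now on we label the singularities so that $m_1=-1$. For a function $f$ on the signatures of genus $g$, put
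$$Tf(\m)=\sum_{\substack{S\not\ni1\\ m_S=-2}}2(|S|-1)!\sum_{j\notin S}(m_j+1)\,f(\m_{S^c}-2_j).$$
Lemma \ref{reduction} and \eqref{sv} give
\begin{equation}\label{defect}
L^+(\cQ(\m))\le g^2\,\frac{nN-TN}{nN}.
\end{equation}
We have to show that the right-hand side is $O(1/\sigma)$.

\section{Hodge integrals.}

Attach a vector $\phi_1$ to the branch points and a vector $\phi_0$ to the other marked points. Let $\Omega_{g,n}$ be the push-forward to $\Mb_{g,n}$ of $\sum_ic_i(E)\,w^{\operatorname{rk}E-i}$, divided by $w$ where the cover is trivial. Up to signs this is the equivariant Gromov--Witten theory of $[\mathbb C/\mathbb Z_2]$, a case of Chiodo's classes (see \cite{LPSZ}). It is a cohomological field theory with unit $\phi_0$ and diagonal metric $(\phi_0,\phi_0)=1/(2w)$, $(\phi_1,\phi_1)=1/2$. It is polynomial in $w$ as soon as one entry is $\phi_1$.

For $m\ge-2$ write $\beta=(m+1)/2$ and
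$$\gamma_m=2\Gamma(\beta+1)\,\psi^\beta\phi_1\quad(m\text{ odd}),\qquad\gamma_m=\tfrac2{\sqrt\pi}\,\Gamma(\beta+1)\,\psi^{\beta+1/2}\phi_0\quad(m\text{ even}).$$
Define $\Nb(\m)=\langle\gamma_{m_1},\dots,\gamma_{m_n}\rangle_g$, evaluated at $w=0$. This is a positive multiple of
$$\int_\cM c_e(E)\prod_i\psi_i^{\lfloor m_i/2\rfloor+1}.$$
We allow a bounded number of entries $0$ and $-2$. Since $\gamma_0=\psi\phi_0$ and $\gamma_{-2}=2\phi_0$, the dilaton and string equations remove them one at a time, each with total coefficient $O(n)$.

Let $t=\sum_{m\ge-1}u_m\gamma_m$, where the $u_m$ are formal variables, and let
$$F=\sum_k\frac1{k!}\langle\gamma_{-1},t^{\otimes k}\rangle_g\Big|_{w=0}.$$
Let $x$ be the power series without constant term that solves $x=\sum u_mx^{m+1}$. This is a change of variables of Itzykson--Zuber type. For $d\ge1$ put $f_d(m)=2\beta(\beta-1)\cdots(\beta-d+1)$ and
$$Y_{d,1}=\sum_{m\ge2d-1}f_d(m)u_mx^m,\qquad Y_{d,0}=u_{2d-2}x^{2d-2},\qquad y=Y_{1,1}=\sum_{m\ge1}(m+1)u_mx^m.$$
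For a multiset $\dd$ of $j$ pairs $(d_l,\epsilon_l)$ with $d_l\ge2$, write $Y_\dd=\prod Y_{d_l,\epsilon_l}$ and $|\dd|=\sum(d_l-1)$.

\begin{lemma}\label{structure}
In genus $0$ we have $\Nb=4(n-3)!$. For $g\ge1$ the following holds.
\begin{enumerate}
\item[(a)] $F$ is a power series with non-negative coefficients in $x$ and the series $x^{2-2d-\epsilon}Y_{d,\epsilon}$, $d\ge1$.
\item[(b)] At $u_0=0$ it takes the form
$$F=x^{3-4g}\sum_{|\dd|\le3g-2}G_\dd(y)\,Y_\dd,$$
where $(1-y)^{5g-3+j-|\dd|}G_\dd(y)$ is a polynomial.
\item[(c)] If $|\dd|=3g-2$ and all $\epsilon_l=1$, this polynomial is a positive constant.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Omega^x$ be the shift of $\Omega$ by $2x\phi_1$. It is obtained by adding $\ell$ entries $2x\phi_1$, forgetting these points, dividing by $\ell!$ and summing over $\ell$. The sum is finite for degree reasons, and $\Omega^x$ is again a cohomological field theory with unit. In genus $0$, the only nonzero invariant without $\psi$ classes and with more than three points is $\langle\phi_1^{\otimes4}\rangle=1/4$. So the product of $\Omega^x$ is given by
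$$\phi_1*\phi_1=w\phi_0+x\phi_1.$$

The relation between descendants and ancestors \cite{KM,Gi} reads
\begin{equation}\label{ancestor}
F=\sum_k\frac1{k!}\int_{\Mb_{g,k+1}}\Omega^x(\gamma_{-1},\bar t^{\,\otimes k}),\qquad\bar t=[\mathsf St]_+-2x\phi_1.
\end{equation}
Here $\mathsf S=1+O(\psi^{-1})$ solves $\psi\,\partial_x\mathsf S=2\phi_1*\mathsf S$ with $\mathsf S=1$ at $x=0$, and $[\ ]_+$ discards the negative powers of $\psi$. Everything is polynomial in $w$. At $w=0$,
$$\mathsf S\phi_1=\exp(x^2/\psi)\,\phi_1,\qquad\mathsf S\phi_0=\phi_0+\sum_{c\ge1}\frac{\sqrt\pi\,x^{2c-1}}{\Gamma(c+1/2)}\,\psi^{-c}\phi_1.$$
Thus $[\mathsf S\gamma_m]_+=\sum_{0\le d\le\beta}f_d(m)x^{m+1-2d}\psi^d\phi_1$, with $f_0=2$, plus $\gamma_m$ itself when $m$ is even. By the choice of $x$, the constant term of $\bar t$ vanishes. For $d\ge1$, the coefficient of $\psi^d\phi_\epsilon$ in $\bar t$ is a positive multiple of $x^{2-2d-\epsilon}Y_{d,\epsilon}$. For $\psi\phi_1$ it is exactly $y/x$.

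At $w=0$, each integral in \eqref{ancestor} is a power $x^\ell$, $\ell\ge0$, times an integral of $c_e(E)$ against nef divisors. The latter is non-negative \cite{FL}, which proves (a). Counting dimensions gives $\ell+\sum(2-2d-\epsilon)=3-4g$, where the sum is over the entries $\psi^d\phi_\epsilon$, and also $|\dd|\le3g-2$. Hence $F$ has the form in (b), where $G_\dd(y)$ is a positive multiple of the value at $w=0$, $x=1$ of
$$G(y;w)=\sum_k\frac{y^k}{k!}\int\Omega^x\big(\phi_1,\psi^{d_1}\phi_{\epsilon_1},\dots,\psi^{d_j}\phi_{\epsilon_j},(\psi\phi_1)^{\otimes k}\big).$$

For $x=1$ and small $w\ne0$, multiplication by $\phi_1$ has distinct eigenvalues $x_+\to1$ and $x_-\to0$. Teleman's theorem \cite{Te}, in the form of \cite[Section 2]{PPZ}, then writes $\Omega^x$ as a sum over stable graphs whose vertices are labeled by $\pm$. The half-edges carry power series in $\psi$, and there are additional legs carrying series $O(\psi^2)$. At a vertex labeled $\pm$, a leg $\psi\phi_1$ contributes $x_\pm\psi+O(\psi^2)$.

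By the dilaton equation, the terms $x_\pm\psi$ sum to $(1-x_\pm y)^{-(2g_v-2+n_v)}$, where $n_v$ counts the other half-edges and legs at the vertex. Rational vertices with $n_v\le2$ vanish by dimension. Let $q$ be the number of legs carrying a term $O(\psi^2)$, apart from the $1+j$ distinguished legs. By dimension, $q\le3g-2-|\dd|$. So there are finitely many terms, and the total exponent in each is
$$2g-1+j+q\le a,\qquad\text{where }a=5g-3+j-|\dd|.$$
Therefore $(1-x_+y)^a(1-x_-y)^aG(y;w)$ is a polynomial in $y$, of degree bounded independently of $w$. Its coefficients are continuous at $w=0$, and (b) follows.

If $|\dd|=3g-2$, only the degree zero part of $\Omega^x$ contributes. On $k'$ entries $\phi_1$, at $w=0$, this part equals $2^{g-1}x^{2g-2+k'}$. Integrals of $\psi$ classes of top degree are positive, so the dilaton equation gives (c).

In genus $0$, the same computation with three entries $\gamma_{-1}$ and $u_0=0$ gives the series $4x/(1-y)$. Formula \eqref{lagrange} below yields $\Nb=4(n-3)!$.
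\end{proof}

We now extract coefficients, for signatures without entries $0$. For $I\subset\{2,\dots,n\}$, let $\partial_I$ denote $\prod_{i\in I}\partial/\partial u_{m_i}$ at $u=0$. On Laurent series in $u_{-1}$ it denotes the corresponding multiple of a coefficient. Thus $\Nb(\m)=\partial_{\{2,\dots,n\}}F$. Lagrange inversion gives
\begin{equation}\label{lagrange}
\partial_I\frac{x^\ell}{1-y}=|I|!\quad\text{if }m_I=-\ell,\qquad\partial_Sx^2=2(|S|-1)!\quad\text{if }m_S=-2,
\end{equation}
and these derivatives vanish otherwise. The first formula also holds for $\ell<0$. Indeed, $x^\ell/(1-y)$ is the residue at $z=x$ of $z^{\ell-1}dz/(1-\sum u_mz^m)$, and the residue at $z=0$ involves only negative powers of $u_{-1}$.

\begin{lemma}\label{estimates}
We have $\Nb\lesssim B$. If $g\ge1$ and no entry is $0$ or $-2$, then
$$n\Nb-T\Nb\lesssim nB/\sigma.$$
\end{lemma}

\begin{proof}
By the string and dilaton equations and Lemma \ref{structure}, we may assume that no entry is $0$ or $-2$ and that $g\ge1$. Let $J$ be a set of $j\le3g-2$ zeros, and put $I=\{2,\dots,n\}\setminus J$ and $\ell=-m_I$. By \eqref{lagrange},
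$$\partial_I\frac{x^\ell y^k}{1-y}=k!\,(|I|-k)!\sum_{K\subset I,\ |K|=k}\ \prod_{i\in K}(m_i+1).$$
This is $O(|I|!)$ for bounded $k$. Summing over $k$ with the beta integral, we obtain for $a\ge1$
$$\partial_I\frac{x^\ell}{(1-y)^{a+1}}=\frac{(|I|+a)!}{(a-1)!}\int_0^1\tau^{a-1}\prod_{i\in I}(1+\tau m_i)\,d\tau.$$

To bound the product above, enlarge $I$ to $\{2,\dots,n\}$ and use $\log(1+z)\le z-c\min(z^2,|z|)$, with $c>0$ absolute. Since the sum of the $m_i$ is bounded, the product is $\lesssim\exp(-c'\min(\tau^2\sigma^2,\tau\sigma))$. For $\tau\le1/(4\sigma)$ it is $\gtrsim1$, by $\log(1+z)\ge z-z^2$ and $m_J\le j\sigma$. Hence, for bounded $a\ge0$,
\begin{equation}\label{pole}
\partial_I\frac{x^\ell}{(1-y)^{a+1}}\asymp(n-1-j)!\,(n/\sigma)^a.
\end{equation}

Consider the term $\dd$ in Lemma \ref{structure}(b). Differentiating the variables $u_m$ displayed in $Y_\dd$ selects a set $J$ of $j$ zeros, with total weight
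$$\lesssim\prod_l\sum_i|m_i|^{d_l}\le\sigma^{|\dd|+j}.$$
Expand $G_\dd$ in partial fractions and apply \eqref{pole}. The contribution of $\dd$ to $\Nb$ is then at most a constant times
\begin{equation}\label{term}
\sigma^{|\dd|+j}\,(n-1-j)!\,(n/\sigma)^{5g-4+j-|\dd|}\asymp B\,(n/\sigma^2)^{3g-2-|\dd|}\lesssim B.
\end{equation}

For the second estimate, introduce the derivation
$$\mathcal D=\sum_{m\ge1}(m+1)\,u_m\Big(\frac\partial{\partial u_m}-x^2\frac\partial{\partial u_{m-2}}\Big).$$
By \eqref{lagrange}, $\partial_{\{2,\dots,n\}}\mathcal DF=(n+4g-4)\Nb-T\Nb$. Differentiating the equation of $x$ gives $\mathcal Dx=0$. Moreover,
$$(m+1)\big(f_d(m)-f_d(m-2)\big)=2d\,f_d(m).$$
This identity deals with the terms $m\ge2d+1$ of $Y_{d,1}$, and in the two remaining terms $m+1\le2d+1$. So
$$\mathcal DY_{d,\epsilon}\le(2d+1)\,Y_{d,\epsilon}$$
term by term in the monomials $u_mx^m$; the case $\epsilon=0$ is immediate. In particular $\mathcal DY_{1,0}\le0$ at $u_0=0$.

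By Lemma \ref{structure}(a), the coefficients of $\mathcal DF$ at $u_0=0$ are therefore bounded above by a constant times those of
$$x^{3-4g}\sum_\dd\big(y\,G_\dd'(y)+G_\dd(y)\big)\,Y_\dd.$$
The order of each pole has increased by at most one. By \eqref{pole}, this multiplies the bound \eqref{term} by $n/\sigma$.
\end{proof}

\section{Volumes.}

The stratum lifts to $\mathbb P(E)$ by writing $q=\omega^2$ on the double cover. Let $Z_\m$ be the closure of this lift. It has dimension $2e-1+r$. Over the compact type locus we represent $\xi$ and $\lambda_E=c_1(E)$ by the curvature forms of the Hodge metric, and the $h_{ij}$ by Betti forms.

The next lemma is close to \cite{CMZ1} and to Guo's integration formula \cite{Gu}. We prove the version that we need.

\begin{lemma}\label{chernweil}
Every monomial of top degree in the forms $\xi$, $\lambda_E$, $h_{ij}$ is absolutely integrable on the compact type part of $Z_\m$. The integral of the form $\zeta\det(h_{ij})$ equals the corresponding intersection number on $Z_\m$.
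\end{lemma}

\begin{proof}
Pass to a smooth projective variety, generically finite over $Z_\m$, in which the compact type part $U$ is the complement of a divisor $D$. Fix a K\"ahler form $\vartheta$ in a sufficiently ample class. Put $\varrho=-\log\|s_D\|\ge1$, where $s_D$ is the canonical section of $\mathcal O(D)$ with a smooth metric.

Let $\eta$ and $\eta'=\eta+dd^c\varphi$ be closed semipositive forms on $U$, with $\varphi\ge-\epsilon\varrho-O(1)$. Let $\Theta$ be a product of closed semipositive forms. We claim that
\begin{equation}\label{compare}
\int_U\eta\wedge\Theta\le\int_U(\eta'+2C\epsilon\vartheta)\wedge\Theta,
\end{equation}
where $C$ is chosen so that $\pm2\,dd^c\varrho\le C\vartheta$. Let $\chi$ be a regularized maximum of $\varphi+2\epsilon\varrho$ and a constant $R$. The form $\eta+C\epsilon\vartheta+dd^c\chi$ is semipositive, and dominates $\eta$ on compact sets which exhaust $U$ as $R\to\infty$. It differs from $\eta'+C\epsilon\vartheta+2\epsilon\,dd^c\varrho$ by $dd^c$ of a compactly supported function. So \eqref{compare} follows from Stokes' theorem.

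Call a closed semipositive form $\eta$ on $U$ \emph{tame} if, for $\epsilon=k^{-2}$ and every integer $k\ge1$,
$$\eta+\epsilon\vartheta=\eta_\epsilon+dd^c\varphi_\epsilon,\qquad|\varphi_\epsilon|\le C'\epsilon\varrho+O_\epsilon(1),$$
where $\eta_\epsilon$ is smooth and semipositive on some modification that is an isomorphism over $U$. By \eqref{compare}, all mixed integrals of tame forms, their approximations and $\vartheta$ are bounded uniformly in $\epsilon$. Using \eqref{compare} in both directions, one factor at a time, we see that the integral of a product of tame forms is the limit of the intersection numbers of the $\eta_\epsilon$.

The Hodge metric is comparable to a smooth metric up to powers of $\varrho$. Hence $\lambda_E+C_2\vartheta$ and $\xi+C_1\lambda_E+C_2\vartheta$ are tame for suitable large $C_1,C_2$.

The forms $h(\mathbf a)$ are tame by Tate's limit argument. Choose a projective compactification of the family of Prym varieties on which the polarization, twisted by the class of $\vartheta$, extends to an ample class. Tate's telescoping series shows that the canonical metric differs from a smooth positive one by a potential $O(\varrho)$. Pull back by the section $k\sum a_j\nu_j$ and divide by $k^2$ to obtain $\eta_\epsilon$.

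The class of this $\eta_\epsilon$ differs from $h(\mathbf a)+\epsilon\vartheta$ by a divisor lying over $D$, and $\zeta$ vanishes on such divisors. The lemma follows by multilinearity.
\end{proof}

\begin{lemma}\label{wick}
There are absolute constants $\alpha_0,\alpha_1\ne0$ and a constant $\kappa_g>0$ such that
$$V(\m)=\kappa_g\,\alpha_0^r\,\alpha_1^s\int_{Z_\m}\zeta\det(h_{ij}).$$
\end{lemma}

\begin{proof}
Let $U$ be as above, and let $\tilde U\to U$ be the bundle of nonzero vectors $\omega$ in $\mathcal O(-1)$. Let $A=\frac i2\langle\omega,\bar\omega\rangle$ be the area of $\hat X$. By homogeneity, $V$ is twice the integral of $\exp(-A)$ against Lebesgue measure in period coordinates.

These coordinates are the class $\omega\in\mathsf H_{\mathbb C}$ and the $r$ relative periods $\int_{z_j^-}^{z_j^+}\omega=\langle\nu_j,\omega\rangle$. The lattice of anti-invariant relative cycles is the direct sum of $\mathbb Z^r$ and the absolute lattice, and the latter has polarization type $(1^{e-g},2^g)$. Let $\Phi$ be $\exp(-A)$ times the symplectic volume form of $\mathsf H_{\mathbb C}$, and put $\theta_j=\langle d\nu_j,\omega\rangle$. Up to a factor of the shape allowed in the statement, $V$ is the integral over $\tilde U$ of
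$$\Phi\wedge\prod_j\tfrac i2\,\theta_j\wedge\bar\theta_j.$$

We integrate by parts. In a flat real basis of $\mathsf H$, let $\partial_j=\sum_ad\nu_j^a\,\partial/\partial\omega^a$. For any polynomial $P$ in $\omega$, $\bar\omega$ and the $d\nu_i$,
$$d\Big(\sum_ad\nu_j^a\wedge P\wedge\iota_{\partial/\partial\omega^a}\Phi\Big)=\pm\big(\partial_jP-\tfrac i2\,\bar\theta_j\wedge P\big)\wedge\Phi.$$
We have $\partial_j\bar\theta_i=0$ and $\partial_j\theta_i=\pm\langle d\nu_i,d\nu_j\rangle$. Use this identity once for each $j$, to replace $\frac i2\bar\theta_j$ by $\partial_j$. Our form becomes
$$(\pm1)^r\,\Phi\wedge\det\big(\langle d\nu_i,d\nu_j\rangle\big)+d\Psi,$$
where $\Psi$ is invariant under $\mathrm{Sp}(\mathsf H)\ltimes\mathsf H^r$.

We check that $\int d\Psi=0$. Consider the space of all triples formed by a point of Siegel space, a nonzero holomorphic form $\omega$ and a vector $(\nu_j)\in\mathsf H^r$. It is homogeneous under $(\mathrm{Sp}(\mathsf H)\ltimes\mathsf H^r)\times\mathbb C^*$, with compact stabilizers, so it has a complete invariant metric. In this metric $\Psi$ and $d\Psi$ are bounded by $\exp(-A)$ times a sum of positive powers of $A$.

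The quotient of this space by $\mathbb C^*$ has the invariant K\"ahler form $\xi+C_1\lambda_E+\sum h_{jj}$. For this form $U$ has finite volume, by Lemma \ref{chernweil}. So the norms of $\Psi$ and $d\Psi$ are integrable on $\tilde U$. Finally, $\tilde U$ maps properly to the arithmetic quotient of the homogeneous space, because the Prym variety degenerates along $D$. Completeness then provides compactly supported cutoff functions whose gradients tend to zero uniformly. Stokes' theorem gives $\int d\Psi=0$.

The Hermitian form $A$ has signature $(e,e)$. Integrating $\Phi$ over the fibers $\mathbb C^*$ therefore gives a positive multiple of the form $\zeta$, with a factor exponential in $e$ (compare \cite{Sa} and \cite[Section 2]{CMS}). We conclude by Lemma \ref{chernweil}.
\end{proof}

\begin{lemma}\label{approx}
There is a constant $\kappa_g>0$ such that $N=\kappa_g\Nb+O(B/\sigma)$.
\end{lemma}

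\begin{proof}
Let $\bmu$ be a list with $-1\le\mu_i\le m_i$ and $\mu_i\equiv m_i\pmod2$. Let $Z_{\bmu}\subset\mathbb P(E)$ be the closure of the locus of smooth curves on which $\omega^2$ has order at least $\mu_i$ at each $z_i$. By the dimension formula for strata, $Z_{\bmu}$ has the expected codimension. At its general points the orders are exactly the $\mu_i$, and the remaining zeros of $\omega$, which we call free, are simple. Put
$$W(\m,\bmu)=2^n\pi^{(s-r)/2}\prod_i\frac{\Gamma(m_i/2+3/2)}{\Gamma(\mu_i/2+1)}\int_{Z_{\bmu}}\zeta\det(h_{ij})\prod_i\psi_i^{(m_i-\mu_i)/2}.$$
We claim that
\begin{equation}\label{claim}
W(\m,\bmu)=\Nb(\m)+O(B/\sigma),\quad\text{with no error term in genus }0.
\end{equation}

This implies the lemma. Indeed, Lemma \ref{wick} gives $N=\kappa_g\alpha_0^r\alpha_1^s\,W(\m,\m)$ after a change of the constants. In genus $0$, the ratio $N/\Nb$ is constant by \eqref{genus0} and Lemma \ref{structure}. Hence $\alpha_0=\alpha_1^2=1$, and $s$ is even.

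We prove \eqref{claim} by induction on the genus. By Lemma \ref{estimates}, we may assume that $W=O(B)$ in lower genus.

\smallskip
\emph{Step 1: all $\mu_i\in\{-1,0\}$.} Here $Z_{\bmu}=\mathbb P(E)$, so we integrate over $\cM$ with $c_e(E)$ in place of $\zeta$. Expand $\det(h_{ij})$ by \eqref{height} and the Cauchy--Binet formula. The term $\prod\psi_j$ gives exactly $\Nb(\m)$.

In any other term, the classes $\psi_j$ for $j$ in some set $I$ are replaced by $|I|$ distinct divisors $\Delta$. The coefficient is, up to sign, the square of a minor of the matrix of signs in \eqref{height}. On the intersection of these divisors the tails are nested or disjoint. Suppose that there are $b$ maximal tails, and that the $l$-th has genus $g_l$ and $t_l$ marked points.

The minor vanishes unless each maximal tail contains as many of the divisors as elements of $I$. Also $c_e(E)$ induces $\lambda_{g_l}$ on this tail. So the class induced on $\Mb_{g_l,t_l+1}$ has degree $g_l+t_l-1+\sum m_i/2$, the sum being over the points on the tail. A nonzero integral requires $\sum m_i/2=2g_l-1$. Thus $g_l\ge1$, the $t_l$ are bounded, and the tails contribute bounded factors.

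Put $\bar g=\sum g_l\ge b$ and $t=\sum t_l$. There are $O(n^t)$ choices for the points on the tails. The rest of the curve contributes a number $\Nb$ of genus $g-\bar g$ with $n-t+b$ entries, of which $b$ equal $-2$. By Lemma \ref{estimates} the total is
$$\lesssim n^t\,(n-t+b)!\;n^{2g-2\bar g-3}\sigma^{g-\bar g}\lesssim B\,n^{b-2\bar g}\sigma^{-\bar g}\le B/\sigma.$$

\smallskip
\emph{Step 2: raising $\mu_i$ to $\mu_i+2$.} The leading coefficient of $\omega$ at $z_i$ is a section, on $Z_{\bmu}$, of a line bundle of class $(\mu_i/2+1)\psi_i+\xi$. Over smooth curves it vanishes along $Z_{\bmu+2_i}$. The vanishing is simple, as one sees by breaking up the zero locally. Since $\zeta\xi=0$, the difference $W(\m,\bmu)-W(\m,\bmu+2_i)$ comes only from the boundary zeros of this section.

We describe these zeros on the multi-scale compactification, with the free zeros unlabeled, which maps birationally to $Z_{\bmu}$. We use the following facts from \cite{BCGGM,CMZ2,CoMS}. The section can vanish only along two-level divisors with $z_i$ on the lower level. If the component of $z_i$ stays stable when the free zeros are forgotten, the order of vanishing is the least common multiple $\ell$ of the prong numbers $k_l$ of the nodes of $\hat X$. Such a divisor covers the product of its two level strata with degree $\prod k_l/\ell$, up to automorphisms and choices of sheets. The product is over the nodes of $X$.

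Consider a divisor with a nonzero contribution. On it, $\mathcal O(-1)$ lies in the Hodge bundle $E'\subset E$ of the upper level, so $\xi^{2\operatorname{rk}E'}=0$. Hence $E'$ has rank $e$. The cover is thus of compact type, and the lower components carry no anti-invariant holomorphic forms.

The residues at the nodes form an anti-invariant cycle, so they all vanish. Each lower component of $X$ can then be rescaled separately without changing the image in $\mathbb P(E)$. Since the divisor is not contracted, there is only one lower component $X'$.

As $X'$ has no anti-invariant forms, it is one of the following.
\begin{itemize}
\item \emph{Elliptic, with a nontrivial unbranched cover.} By compact type, all other components would be Abelian tails. This contradicts $s>0$.
\item \emph{Rational, with two branch points.} An even point $z_j$ on $X'$ would make $\nu_j$ torsion, and then $\det(h_{ij})=0$. So $z_i$ is odd. The other branch point is a node, for otherwise compact type would force $s=2$.
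\item \emph{Rational, with trivial cover.} Then $z_i$ is even. A second even point $z_j$ on $X'$ would give $\nu_j=\pm\nu_i$ up to torsion, and again $\det(h_{ij})=0$.
\end{itemize}
So $z_i$ is the only marked point on $X'$. By compact type, $X'$ meets one main component, which has a nontrivial cover, and $b$ Abelian tails of genera $g_l\ge1$, each in one node. The case $b=0$ maps to the locus of smooth curves and has been counted. So $b\ge1$.

The lower differential is $df$, where $f$ is a rational function with prescribed orders at $z_i$ and at the nodes. For fixed positions of these points, such functions form an open subset of a vector space. The divisor is contracted unless this space is a line. In that case the lower level is birational to $\Mb_{0,b+2}$. The remaining power of $\psi_i$ must then be $b-1$, and its integral is $1$. Thus $m_i-\mu_i=2b$.

On the upper level, $E$ and the Prym variety split into the main part and the tails. If $z_i$ is even, replace $\nu_j$ by $\nu_j\mp\nu_i$ for the points $z_j$ on the tails. The matrix $(h_{ij})$ is now block diagonal. Segre classes are multiplicative, and $\xi^{2\operatorname{rk}}=0$ on each factor. So the integral of $\zeta\det(h_{ij})$ against the remaining $\psi$ classes is the product of the analogous integrals over the main component and over the tails.

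On the $l$-th tail, the dimensions match only if $k_l-1+\sum m_j/2=2g_l-2$, the sum being over the even points on that tail. So $k_l$ and the total number $t$ of points on the tails are bounded, and the tails contribute bounded factors.

Put $\bar g=\sum g_l\ge b$. The main component contributes a number $W(\m',\bmu')$ of genus $g-\bar g$ with $n-t$ entries. In it, $z_i$ is replaced by the node, with $m_i'=\mu_i'$ and $m_i-4\bar g\le m_i'\le m_i$. The prong number at this node is $O(m_i+2)$. The ratio of the gamma factors in the two numbers $W$ is $O((m_i+2)^{b-1})$. There are $O(n^t)$ choices for the points on the tails. By induction, the contribution is
$$\lesssim(m_i+2)^b\,n^t\,(n-t)!\;n^{2g-2\bar g-3}\sigma^{g-\bar g}\lesssim(m_i+2)^b\,n^{-2\bar g}\sigma^{-\bar g}B.$$

For each $i$, only the steps with $m_i-\mu_i\le2g$ contribute. Since $\sum_i(m_i+2)^b\lesssim n^b$, the sum over all steps is $O(B/\sigma)$. In genus $0$ there are no tails of positive genus, so neither step produces an error. This proves \eqref{claim}.
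\end{proof}

\begin{lemma}\label{lower}
For $p$ large, $N\asymp B$.
\end{lemma}

\begin{proof}
By \eqref{genus0} and the rule for marked points, we may assume that $g\ge1$ and that no entry is $0$. By Lemmas \ref{estimates} and \ref{approx} it is enough to show $\Nb\gtrsim B$. All the terms in Lemma \ref{structure}(b) contribute non-negatively, so one suitable $\dd$ suffices.

Suppose that $\sigma^2\ge8n$, so that $\sum_{m_i\ge3}m_i^2\ge\sigma^2/2$. Take $\dd$ as in Lemma \ref{structure}(c). By \eqref{pole}, it contributes
$$\asymp B\,\sigma^{-\sum d_l}\sum\prod_lf_{d_l}(m_{i_l}),$$
where the sum is over distinct zeros with $m_{i_l}\ge2d_l-1$. Fix a small $\varepsilon>0$ depending on $g$. If some $m_i\ge\varepsilon\sigma$, take $j=1$ and $d_1=3g-1$. Otherwise take $j=3g-2$ and all $d_l=2$; then the terms with repeated indices are a small fraction of $(\sum_{m_i\ge3}f_2(m_i))^j$. In both cases we obtain $\gtrsim B$.

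Suppose that $\sigma^2\le8n$, and take $\dd=\emptyset$. For the principal strata this is the only term. If the pole of $G_\emptyset$ had order less than $5g-3$, then \eqref{pole} and Lemma \ref{approx} would give $N=o(B)$ for these strata. This contradicts the asymptotics of their volumes in \cite{CMS}, which say that $N\asymp B$. So the order is $5g-3$. The leading coefficient is positive, because the Taylor coefficients of $G_\emptyset$ are non-negative. By \eqref{pole} this term contributes $\gtrsim B$, since the lower order terms are smaller by a factor $O(\sigma/n)$.
\end{proof}

\section{Proofs of the main results.}

\begin{proof}[Proof of the Theorem]
The estimate for the volumes is Lemma \ref{lower}. For the finitely many strata with few poles, the theorem only needs $L^+>0$, which is due to Trevi\~no \cite{Tr}. So assume that $p$ is large.

We first bound $T(B/\sigma)$. We have
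$$(B/\sigma)(\m_{S^c}-2_j)\le(n-1-|S|)!\;n^{2g-2}\sigma^{g-1},\qquad\sum_j(m_j+1)\lesssim n.$$
By the cycle lemma, $2(|S|-1)!$ is the number of orderings of $S$ whose partial sums of the $m_i$ first reach $-2$ at the end. An ordering of $\{2,\dots,n\}$ has at most one such initial segment. Hence
$$\sum_S2(|S|-1)!\,(n-1-|S|)!\le(n-1)!,$$
and therefore $T(B/\sigma)\lesssim nB/\sigma$. Lemmas \ref{estimates} and \ref{approx} now give
$$nN-TN=\kappa_g\,(n\Nb-T\Nb)+O(nB/\sigma)\lesssim nB/\sigma.$$
Since $N\asymp B$, inequality \eqref{defect} yields $L^+\lesssim1/\sigma$.

For the lower bound, apply Lemma \ref{lower} in genus $g-1$. Each number $N$ on the right of \eqref{svirr} is $\asymp B/(n^2\sigma)$. The sum of their coefficients is $\gtrsim n^2$, because the orders of the zeros add up to $p+4g-4$. So $c_\irr\gtrsim1/\sigma$, and Lemma \ref{reduction} concludes.
\end{proof}

\begin{remark}
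For $\m=(m,-1^p)$ with $m$ large, only the terms of Lemma \ref{structure} which are linear in the $Y_{d,1}$ contribute. So $\Nb/(p-1)!$ is a polynomial in $m$ of degree $3g-1$, the same for both parities. With Lemma \ref{approx}, this proves the conjecture of Rafi and Zorich \cite{RZ} that their constants $C_g^{\mathrm{even}}$ and $C_g^{\mathrm{odd}}$ are equal.

In genus one the polynomial is $(m+1)^2/24$. The exact formula of \cite{RZ} reads $N=\frac13(m-1)!\,(m+1)(m+1-2/m)$, in agreement with Lemma \ref{approx} for $\kappa_1=8$.
\end{remark}

\begin{proof}[Proof of the Corollary]
Enumerate the countably many proper affine invariant submanifolds of $\cQ$. If the corollary failed, there would be orbit closures $\mathcal N_k$ with $L^+(\mathcal N_k)>2C_g/\sigma$, such that $\mathcal N_k$ is not contained in any of the first $k$ of them. By \cite[Theorem 2.3]{EMM} their measures would converge to the Masur--Veech measure of $\cQ$. As in Lemma \ref{reduction}, we would have $L^+(\mathcal N_k)\to L^+(\cQ)\le C_g/\sigma$, a contradiction.
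\end{proof}

\end{document}
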